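\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\A}{\mathcal A}
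\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathfrak X}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\ip}{\mathbin{\lrcorner}}

\title[Bloch's conjecture for varieties of $K3^{[n]}$-type]{Bloch's conjecture for K3 surfaces and varieties of $K3^{[n]}$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every symplectic birational automorphism of a projective hyper-K\"ahler fourfold of $K3^{[2]}$-type acts trivially on zero-cycles. The same holds in $K3^{[n]}$-type for every $n$, apart from one explicit $2$-adic case in Picard number two, where we prove it for the square of the automorphism. The varieties need not be moduli spaces of sheaves. We also prove Bloch's conjecture for all (anti-)symplectic derived autoequivalences of all projective K3 surfaces, removing the Picard number and genus hypotheses from a theorem of Chen and Li.
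\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a complex projective hyper-K\"ahler variety with symplectic form $\sigma$. A birational automorphism $f$ is \emph{symplectic} if $f^*\sigma=\sigma$. Such an $f$ fixes every holomorphic form, so the conjectures of Bloch and Beilinson give the following prediction.

\begin{conjecture}\label{conj}
Every symplectic birational automorphism of $X$ acts as the identity on $\CH_0(X)$.
\end{conjecture}

For a K3 surface $S$ there is a derived version. An autoequivalence of $D^b(S)$ is symplectic (resp.\ anti-symplectic) if it acts as $\id$ (resp.\ $-\id$) on the transcendental lattice. It should then act by the same sign on $\CH_0(S)_{\hom}$.

\subsection{Summary of known results}

\begin{theorem}\label{thm:known}
The derived version holds for a K3 surface $S$ in the following cases:
\begin{enumerate}
\item $\rho(S)\ge3$ \cite[Theorem~1.3]{LYZ};
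\item $\NS(S)$ is anisotropic of rank two, or a modular curve attached to $\NS(S)$ has genus zero \cite{CL}.
\end{enumerate}
Conjecture~\ref{conj} holds for all K3 surfaces \cite{CL}. For $X$ of $K3^{[n]}$-type it holds in the following cases \cite[Theorems~1.5 and 1.7]{LYZ}:
\begin{enumerate}[resume]
\item $X$ is a moduli space of stable objects on a K3 surface and $\rho(X)\ge4$;
\item $f$ preserves a birational Lagrangian fibration;
\item $f$ has finite order other than $2$ and $4$, or $f$ is an involution whose coinvariant lattice in the Markman--Mukai lattice is not $E_8(-2)$.
\end{enumerate}
\end{theorem}

Automorphisms of finite order of K3 surfaces had been treated by Voisin and Huybrechts \cite{Voi,Huy12}. The proofs of (1) and (2) start from Huybrechts' theorem that the action of an autoequivalence on cohomology determines its action on Chow groups \cite{Huy10}. They then factor isometries into reflective involutions and unipotents. Chen and Li show that such a factorization need not exist in Picard number at most two. The proofs of (3)--(5), and of their Kummer-type analogue in \cite{CLZ}, pass through a possibly twisted surface on which $X$ is a moduli space. When $\rho(X)\le3$ there is often no such surface.

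\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $X$ be a projective hyper-K\"ahler variety of $K3^{[n]}$-type, $n\ge2$, and let $f$ be a symplectic birational automorphism of $X$. Then $f_*=\id$ on $\CH_0(X)$ as soon as one of the following conditions is satisfied:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\rho(X)\ne2$;
\item the quadratic space $\bigl(\NS(X)\oplus\langle 2n-2\rangle\bigr)\otimes\Q_2$ contains a vector of square $2$;
\item $f$ acts trivially on the discriminant group of $H^2(X,\Z)$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Conjecture~\ref{conj} holds for every projective variety of $K3^{[n]}$-type if $n-1$ is a square in $\Q_2$. In particular it holds for all fourfolds of $K3^{[2]}$-type, including all Fano varieties of lines on cubic fourfolds and all smooth double EPW sextics.
\end{corollary}

For surfaces we obtain the main theorem of \cite{CL} without its hypotheses.

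\begin{theorem}\label{thm:K3}
On any complex projective K3 surface $S$, every symplectic (resp.\ anti-symplectic) derived autoequivalence acts as $\id$ (resp.\ $-\id$) on $\CH_0(S)_{\hom}$.
\end{theorem}

\begin{remark}
We fall short of the full conjecture in one case. If (i), (ii) and (iii) all fail, we only obtain $f_*^2=\id$, by applying (iii) to $f^2$. The obstacle is the dyadic hypothesis in Lemma~\ref{lem:max}(d).
\end{remark}

\subsection{Symmetric powers and the congruence subgroup problem}

As in \cite{LYZ,CL}, the arithmetic input is the congruence subgroup property. We apply it to a larger lattice. Passing from $S$ to $S^{[m]}$ adds a vector to the algebraic Mukai lattice, and for suitable $m$ the arithmetic group becomes irreducible of higher rank. Line bundles act unipotently on Chow groups, and this forces a subgroup of finite index to act through an algebraic representation. A count of weights then shows that $\CH_0(S)_{\hom}$ is a trivial representation.

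When there is no surface, we replace $D^b(S)$ by a formal noncommutative deformation. The finite group that remains is killed by passing to isogenous varieties with maximal transcendental lattice.

Several ideas come from elsewhere. Proposition~\ref{prop:rigid} adapts the generic deformation argument of \cite{HMS,Huy10}. For Hilbert schemes, an action of the same Lie algebra on Chow groups was constructed by Oberdieck \cite{Obe}. Deforming $D^b(S)$ together with a moduli space is due to Markman and Mehrotra \cite{MM}. That symmetric powers of K3 categories can be commutative is modelled on a conjecture of Galkin; see \cite{KS}. The passage from objects to points is that of Marian and Zhao \cite{MZ}, and the isogenies are of the kind studied by Markman \cite{Mar24}.

\subsection*{Organization of the paper}
Section~\ref{sec:lattices} contains the arithmetic. Section~\ref{sec:HK} studies equivalences of varieties of $K3^{[n]}$-type. Theorem~\ref{thm:K3} is proved in Section~\ref{sec:K3}. Section~\ref{sec:NC} constructs the deformed categories, and Section~\ref{sec:end} proves Theorem~\ref{thm:main}.

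From now on Chow groups have rational coefficients. This loses nothing, since the groups $\CH_0$ above are torsion-free by Roitman's theorem.

\section{Orthogonal transformations of lattices}\label{sec:lattices}

\subsection{Elementary subgroups}

For an even lattice $L$ put $q(x)=(x,x)/2$. Let $C(L)$ be the Clifford algebra, with $x^2=q(x)$ and reversal $g\mapsto g^*$. The group $\Spin(L)$ consists of the even $g\in C(L)$ with $gg^*=1$ and $gLg^{-1}=L$.

Let $N$ be a primitive sublattice of signature $(2,r)$ of an even unimodular lattice. Let $\widetilde O(N)$ be the group of isometries which extend by the identity on $N^\perp$. Each $\gamma\in\widetilde O(N)$ has the form $x\mapsto\det(\gamma)\,gxg^{-1}$ for a homogeneous $g\in C(N)$ with $gg^*=\pm1$. Indeed, this holds for the unimodular lattice \cite[IV.6]{Knus}, and $g$ lies in $C(N)$ because it supercommutes with $N^\perp$. If $\gamma$ has determinant $1$ and preserves the orientation of positive planes, then $g\in\Spin(N)$. If it has determinant $-1$ and reverses the orientation, then $g$ is odd and $gg^*=1$.

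Call an even lattice $M$ of signature $(1,\rho-1)$ \emph{admissible} if $\rho\ge3$, or if $\rho=2$ and $M$ is anisotropic. Let $U=\Z e\oplus\Z f$ be the hyperbolic plane. Let $E(M)\subset\Spin(U\oplus M)$ be generated by the elements $1+ex$ and $1+fx$ for $x\in M$. They act as Eichler transvections.

\begin{theorem}\label{thm:arith}
Let $M$ be admissible.
\begin{enumerate}[label=\textup{(\alph*)}]
\item \textup{(Vaserstein, Raghunathan, Venkataramana; see \cite[Theorem~1]{Ven}.)} For every $k\geq 1$, the elements $1+ex$ and $1+fx$ with $x\in kM$ generate a subgroup of finite index in $\Spin(U\oplus M)$.
\item \textup{(\cite{Ser,Kne,Rag}.)} Every subgroup of finite index in $\Spin(U\oplus M)$ is a congruence subgroup.
\end{enumerate}
\end{theorem}

Let $c(M)$ be the greatest common divisor of the values of $q$ on $M$. Dividing by the ideal generated by $M$ gives a ring homomorphism $a\colon C(M)\to\Z/c(M)$.

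\begin{proposition}\label{prop:elem}
Let $M$ be admissible. If $c(M)=1$, then $E(M)=\Spin(U\oplus M)$. In general, $E(M)$ contains every $g\in\Spin(M)$ with $a(g)=1$.
\end{proposition}

\begin{proof}
Let $I\subset C(U\oplus M)$ be the ideal generated by $M$. We show that $E(M)$ contains every $g\in\Spin(U\oplus M)$ with $g\equiv1\bmod I$. By Theorem~\ref{thm:arith}, $E(M)$ is a congruence subgroup. Its adelic closure is the product of its $p$-adic closures $E_p$, so we may work over $\Z_p$. Put
\begin{equation}\label{eq:rad}
 M^{\rm rad}=\{x\in M:\ q(x)\in p\Z_p,\ (x,M)\subset p\Z_p\},
\end{equation}
and let $J$ be the ideal generated by $p$ and $M^{\rm rad}$.

If $p\mid c(M)$, then $g\equiv1\bmod J$. Otherwise the quotient by $J$ is the Clifford algebra of a nondegenerate quadratic space of dimension at least three over $\mathbb F_p$. By Steinberg's theorem, its spin group is generated by the two opposite unipotent subgroups. So in either case we may assume $g\equiv1\bmod J$.

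Now $(geg^{-1},f)$ is a unit. After multiplying by elements $1+fx$ and $1+ex$ with $x\in M^{\rm rad}$, we may assume that $g$ preserves the lines spanned by $e$ and $f$. Then
\[
 g=d(h):=ef\,h+fe\,(h^*)^{-1},
\]
where $h$ lies in the even Clifford group of $M$ and $h\equiv1$ modulo both $I$ and $J$. The same reduction applied to $(1-ex)(1+fy)$ shows that $d(1+xy)\in E_p$ whenever $x,y\in M$ and $1+xy$ is a unit.

Choose a basis $x_i$ of $M$ of which a subset spans $M^{\rm rad}/pM$, and expand $h$ in ordered monomials. Give weight $1$ to this subset, weight $0$ to the other $x_i$, and weight $2$ to $p$. This defines a multiplicative filtration whose first step is $J$. Suppose the quadratic part $\sum b_{ij}x_ix_j$ of $h$ has weight at least $k\ge1$. Then the quadratic part of $\prod(1-b_{ij}x_ix_j)\cdot h$ has weight at least $k+1$. Passing to the limit, we may assume that $h$ has no quadratic part.

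Comparing linear terms in $hx=(hxh^{-1})h$ now shows that $h$ commutes with $M$. So $h$ is a scalar congruent to $1$ modulo $c(M)$. Such a scalar has the form $1+(tx)x$, hence $d(h)\in E_p$.
\end{proof}

\subsection{Unipotent isometries}

The next statement is a form of superrigidity in which the target may have infinite dimension.

\begin{proposition}\label{prop:super}
Let $M$ be admissible and $V=(U\oplus M)_\Q$. Let $E$ be one of the subgroups in Theorem~\ref{thm:arith}(a). Let $A$ be a $\Q$-algebra and $r\colon E\to A^\times$ a homomorphism sending the given generators to unipotent elements. Then $r$ extends to an algebraic homomorphism from $\Spin(V)$ to the unit group of a finite-dimensional subalgebra of $A$.
\end{proposition}

\begin{proof}
Write $r(1+ex)=\exp\varepsilon(x)$ and $r(1+fx)=\exp\varphi(x)$. The maps $\varepsilon,\varphi\colon M_\Q\to A$ are linear, and each has a commutative image consisting of nilpotent elements.

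Let $P\subset M_\Q$ be an anisotropic plane of signature $(1,1)$. Then $\Spin(U_\Q\oplus P)=\SL_2(F)$ for a real quadratic field $F$, and we identify both unipotent subgroups with $F$. We have
\[
 \begin{pmatrix}\lambda^{-1}&0\\0&\lambda\end{pmatrix}=
 \begin{pmatrix}1&-x/\lambda\\0&1\end{pmatrix}
 \begin{pmatrix}1&0\\ \frac{\lambda-1}{x}&1\end{pmatrix}
 \begin{pmatrix}1&x\\0&1\end{pmatrix}
 \begin{pmatrix}1&0\\ \frac{1-\lambda}{x\lambda}&1\end{pmatrix}.
\]
Let $Q(x,\lambda)\in A$ be the corresponding product of four exponentials. If $x,x'$ are sufficiently divisible, then $Q(x,\lambda)=Q(x',\lambda)$ for all $\lambda$ in a subgroup of finite index of the units of norm one. By Zariski density, $Q$ is independent of $x$ as a Laurent polynomial in $x=(x_1,x_2)\in F\otimes\C$ and $\lambda=(l,l^{-1})$.

Write $\varepsilon(x)=x_1e_1+x_2e_2$ and $\varphi(y)=y_1f_1+y_2f_2$. The derivative of $Q$ at $l=1$ is
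\[
 x_1e_1-x_2e_2+\bigl(\exp(-\operatorname{ad}\varepsilon(x))-1\bigr)(f_1/x_1-f_2/x_2).
\]
Its nonconstant coefficients vanish. This gives $[e_1,f_2]=[e_2,f_1]=0$ and $[[e_i,f_i],e_i]=2e_i$. By symmetry, the $e_i,f_i$ belong to two commuting $\mathfrak{sl}_2$-triples.

Thus, for $x,y\in P$, the brackets $[[\varepsilon(x),\varphi(y)],\varepsilon(x)]$ and $[[\varphi(y),\varepsilon(x)],\varphi(y)]$ are given by the same formulas as in $\so(V)$. The pairs $(x,y)$ spanning such a plane are Zariski dense, by weak approximation. After polarization, the formulas for triple brackets therefore hold for all vectors.

Consider the Lie subalgebra of $\so(V)\times A$ generated by the graphs of $\varepsilon$ and $\varphi$. The formulas show that it is a perfect central extension of $\so(V)$. Hence it is the graph of a homomorphism $\so(V)\to A$. The image is spanned by conjugates of the nilpotent elements $\varepsilon(x)$. By the Poincar\'e--Birkhoff--Witt theorem it generates a finite-dimensional algebra. The homomorphism therefore integrates to $\Spin(V)$, and the result agrees with $r$ on the generators.
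\end{proof}

\subsection{Maximal lattices}

An even lattice is \emph{maximal} if it has no proper even overlattice.

\begin{lemma}\label{lem:max}
Let $N$ be maximal and anisotropic of signature $(2,r)$, where $r\in\{1,2\}$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $r=2$, then $N$ contains vectors of squares $2$ and $-2$.
\item If $r=2$, there is a positive vector $w\in N$ with $(w,N)=\Z$ and $c(w^\perp)=1$.
\item If $r=1$, every $g\in\Spin(N)$ is a product $g_1g_2$, where $g_i\in\Spin(w_i^\perp)$ for a positive vector $w_i$ and $a(g_i)=1$.
\item Suppose $r=1$ and $C(N)$ contains an odd element $g$ with $gg^*=1$. If $N\otimes\Q_2$ contains a vector of square $2$, then so does $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $N^{\rm rad}$ at each $p$ as in \eqref{eq:rad}. By maximality, $q/p$ is anisotropic on $N^{\rm rad}/pN$, so this space has dimension at most two. By Eichler's theorem, all maximal lattices in $N_\Q$ are isometric \cite[\S\S91, 102, 104]{OM}. Hence $q$ represents on $N$ every integer that it represents on $N_\Q$. This gives (a).

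(b) Each $N\otimes\Z_p$ contains a unimodular plane. In it there are two orthogonal vectors on which $q$ is a unit. Choose $w$ primitive, positive, and close to the first of them up to a unit at each $p\mid\det N$. At the other primes both conditions are automatic.

(c) An element $h\in\Spin(N)$ with $|\tr h|>2$ lies in $\Spin(P)$, where $P$ is the orthogonal complement of its positive axis. We have $4\nmid c(P)$. Otherwise some primitive $x\in P$ would satisfy $(x,N)\subset2\Z$, and $x/2$ would generate an even overlattice. Moreover $a(h)^2=1$ and $\tr h\equiv2a(h)\bmod c(P)$. So $a(h)=1$ provided that $\tr h\not\equiv-2\bmod p$ for each odd $p\mid c(P)$. Every such $p$ divides $\det N$.

For each odd $p\mid\det N$ choose a sign $s_p$ with $s_p\tr g\not\equiv-2\bmod p$. Choose also a nondegenerate primitive plane $P_p\subset N\otimes\Z_p$ on which $q$ takes a unit value, and an element $h_p\ne1$ of $\Spin(P_p)$ with $h_p\equiv1\bmod p$. By strong approximation, take $g_1\in\Spin(N)$ close to $s_ph_p$ at these primes, and put $g_2=g_1^{-1}g$. We can make both traces large by multiplying $g_1$ by a high power of a general hyperbolic element of a deep congruence subgroup. For $g_1$, the number $c(P)$ has no odd prime factor. For $g_2$, the trace condition holds.

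(d) By Hasse--Minkowski it suffices to represent $1$ by $q$ at odd primes $p$. This is clear if $\dim N/N^{\rm rad}\ge2$. Otherwise this quotient is spanned by one vector $x$, and $g$ reduces to a multiple $sx$. Then $s^2q(x)\equiv1\bmod p$, and Hensel's lemma applies.
\end{proof}

\section{Equivalences of varieties of \texorpdfstring{$K3^{[n]}$}{K3[n]}-type}\label{sec:HK}

\subsection{The extended Mukai lattice}

Let $X$ be projective of $K3^{[n]}$-type with $n\ge2$. Put
\[
 \widetilde H(X)=\Q\alpha\oplus H^2(X,\Q)\oplus\Q\beta,\qquad \alpha^2=\beta^2=0,\quad(\alpha,\beta)=-1.
\]
The Looijenga--Lunts--Verbitsky algebra $\so(\widetilde H(X))$ acts on $H^*(X,\Q)$; see \cite{Tae,Bec}. Cup product with $x\in H^2$ corresponds to the map $\alpha\mapsto x$, $y\mapsto(x,y)\beta$. We denote its exponential by $e^x$. The subring generated by $H^2$ is the harmonic part of $\Sym^n\widetilde H(X)$, and $\beta^n$ corresponds to the class of a point.

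For $b\in\frac1rH^2(X,\Z)$, let $D(X,b)$ be the derived category of twisted sheaves on the associated $\mu_r$-gerbe. We choose signs so that twisted line bundles have $c_1\in b+H^2(X,\Z)$. An equivalence $\Phi\colon D(X,b)\to D(Y,b')$ with kernel $P$ has a class
\[
 [\Phi]=\ch(P)\sqrt{\mathrm{td}}\in\CH^*(X\times Y),
\]
compatible with composition. Write $\Phi^H$ for its action on cohomology.

We say that $\Phi$ \emph{lies over} an isometry $\gamma\colon\widetilde H(X)\to\widetilde H(Y)$ if conjugation by $\Phi^H$ and by $\gamma$ agree on $\so(\widetilde H(X))$. Then $\Phi^H=\pm\Sym^n\gamma$ on the subring generated by $H^2$. We call $\Phi$ \emph{normalized} if the sign is $+$; this can be arranged by a shift. The same terms apply to anti-equivalences. Here the duality $\DD$ acts by $(-1)^k$ on $\CH^k$ and $H^{2k}$, and it lies over the isometry which fixes $\alpha,\beta$ and is $-1$ on $H^2$.

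\begin{lemma}\label{lem:deform}
Let $\Phi$ lie over $\gamma$. Let $\X,\mathfrak Y$ be formal deformations of $X,Y$ over $\C[[t]]$ whose period lines correspond under $\gamma$. Then $\Phi$ extends uniquely to an equivalence over $\C[[t]]$, twisted by the unique extensions of the gerbes.
\end{lemma}

\begin{proof}
The filtration $\bigoplus_kF^{k+\bullet}H^{2k}$ is determined by the period line through the action of $\so(\widetilde H)$. Hence $\ch(P)$ remains Hodge. By Pridham's theorem, which includes $\mu_r$-twisted complexes \cite{Pri}, the semiregularity map kills each obstruction to extending $P$.

This map is injective. Indeed, $\Ext^i(P,P)\cong\HH^i(X)$. Contracting a polyvector field with the exponential Atiyah class and then applying the semiregularity map gives its contraction with $\ch(P)$ \cite[\S4]{BF}. The latter is injective on $\bigoplus_{i+j=2}H^i(\wedge^jT_X)$, because $\ch(P)$ is an invertible correspondence. Uniqueness follows from $\HH^1(X)=0$.
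\end{proof}

\subsection{Equivalences fixing the class of a point}

\begin{lemma}\label{lem:W}
Let $W$ be an effective $2n$-cycle on $X\times X$, of degree one over the first factor, with $W^*\sigma=\sigma$. Then its dominant component is the graph of a symplectic birational automorphism $f_0$, and $W_*=f_{0*}$ on $\CH_0(X)$. If $W^*=f^*$ on $H^2$ for a birational automorphism $f$, then $f_0=f$.
\end{lemma}

\begin{proof}
The other components act as zero on $\sigma$ and on a general point. This gives the first assertion. For $\omega$ ample we have $f^*\omega=f_0^*\omega+D$ with $D$ effective or zero. Comparing squares gives $(f^*\omega+f_0^*\omega,D)=0$, so $D=0$. Thus $f^*=f_0^*$ on $H^2$. Birational automorphisms act faithfully on $H^2$ in $K3^{[n]}$-type, so $f=f_0$.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $\Phi\colon D(X,b)\to D(X,b')$ be a normalized equivalence over an isometry $\gamma$ fixing $\beta$ and $\sigma$. Let $g$ be the isometry induced on $\beta^\perp/\Q\beta=H^2(X,\Q)$.
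\begin{enumerate}[label=\textup{(\alph*)}]
\item The class $[\Phi]$ is the sum of a cycle $W$ as in Lemma~\ref{lem:W}, with $W_*=g$ on $H^2$, and cycles of smaller dimension. The resulting action $g_*$ on $\CH_0(X)$ depends only on $g$, and not on $\Phi$, $b$ or $b'$.
\item If $\gamma=\id$, then $[\Phi]$ is the class of the diagonal $\Delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
After tensoring with a twisted line bundle and changing $b'$, we may assume that $\gamma$ also fixes $\alpha$. Then $\Phi^H$ preserves degrees.

\emph{Step 1: a generic twisted deformation.}
Choose line bundles $L,L'$ with $\omega=c_1(L')=g\,c_1(L)$ ample. Let $\X'$ be a formal deformation of $X$ whose Kodaira--Spencer class $\eta$ satisfies $\eta\ip\sigma=\omega$. Let $\X$ be the deformation whose period corresponds to that of $\X'$ under $g$.

Lift the transition functions of $L$ and $L'$ to $\X$ and $\X'$, and let $\kappa,\kappa'$ be the logarithms of their coboundaries. For $s\in\C$, multiply the two gerbes by $\exp(s\kappa)$ and $\exp(s\kappa')$. We claim that $P$ extends with these twists.

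For $s\in\Z$ this amounts to extending $(L')^{s}\circ\Phi\circ L^{-s}$, up to the sign of $s$, with the original twists. This equivalence also lies over $\gamma$, so Lemma~\ref{lem:deform} applies. Now treat $s$ as a variable. At each order the obstruction lies in $\Ext^2(P,P)[s]$. It vanishes at all integers, by uniqueness of the extensions, and hence is zero. Fix a very general $s$ and let $\mathcal P$ be the extension.

\emph{Step 2: twisted coherent sheaves on $\X'$ which are flat over $\C[[t]]$ have finite support.}
Let $F$ be the special fibre of such a sheaf, and let $\ch_k(F)=[Z]$ be its leading term. The trace of the first-order obstruction \cite{Toda,BF} gives
\[
 \eta\ip[Z]=0,\qquad \eta\ip\ch_{k+1}(F)=\pm s\,(\eta\ip\omega)\cdot[Z].
\]
Here $\eta\ip\omega$ is a nonzero multiple of $\bar\sigma$. There are only countably many Chern characters and $s$ is very general, so $\bar\sigma\cdot[Z]=0$. By conjugation, $\sigma\cdot[Z]=0$. Contracting with $\eta$ gives $\omega\cdot[Z]=0$. Hence $\dim Z=0$.

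\emph{Step 3: the generic fibre.}
Pass to the rigid analytic generic fibres. The restriction of $\mathcal P$ to a closed point of the first factor has finite support, by Step 2. (For a point defined over a finite extension, first push forward to $\X'$.) This restriction has no negative self-extensions and only scalar endomorphisms. It is therefore a shifted skyscraper sheaf of length one. As in \cite[Lemmas~3.31, 4.5 and Corollary~5.23]{HuyFM}, the generic fibre of $\mathcal P$ is a shifted twisted line bundle on the graph of an isomorphism $\iota$.

Let $\mathcal H$ be the corresponding cohomology sheaf of $\mathcal P$ modulo $t$-power torsion. A torsion sheaf restricts to zero in the Grothendieck group of the special fibre. So $[P]=\pm[\mathcal H/t\mathcal H]$, and the leading term of $\pm[\Phi]$ is the effective specialization $W$ of the graph of $\iota$. Since $\Phi$ is normalized and $\Phi^H$ preserves degrees, the sign is $+$ and $W_*=\Phi^H$.

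\emph{Step 4: uniqueness.}
Suppose that an automorphism of the generic fibre of $\X$ specializes to a cycle $W$ acting trivially on the subring generated by $H^2$. By Lemma~\ref{lem:W}, $W-\Delta$ is effective. Its degree is zero, so $W=\Delta$. The closure of the graph is then finite and birational over the normal formal scheme $\X$. It is thus the graph of an automorphism of $\X$ which is trivial modulo $t$. As $H^0(T_X)=0$, this automorphism is the identity.

Specialization commutes with composition of correspondences, and $\X,\X'$ were chosen using only $g$. So $\iota$ depends only on $g$, which proves (a).

If $\gamma=\id$, then $\mathcal H$ is the direct image under the diagonal of a twisted sheaf which is invertible after inverting $t$. This sheaf differs by $t$-power torsion from its reflexive hull, a twisted line bundle. Hence $[\Phi]=\Delta_*\exp(x)$ for a divisor class $x$. The action on cohomology gives $x=0$.
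\end{proof}

\subsection{The algebraic representation}\label{ss:R}

Let $M=\NS(X)$ be admissible. Put $T=M^\perp\subset H^2(X,\Z)$ and $V=\Q\alpha\oplus M_\Q\oplus\Q\beta$. Fix $b$. Consider the group of those $\gamma\in O(V)$ for which some normalized autoequivalence $\Phi$ of $D(X,b)$ lies over $\gamma\oplus\id_T$. By Proposition~\ref{prop:rigid}(b), the formula $r(\gamma)=[\Phi]$ defines a homomorphism on this group. Line bundles show that $r(e^x)$ is defined and unipotent for $x\in M$.

Suppose that the group contains an element sending $\beta$ to a vector not orthogonal to $\beta$. Conjugation by it gives unipotents for an opposite parabolic subgroup. Proposition~\ref{prop:super} then yields an algebraic representation
\[
 R\colon\Spin(V)\longrightarrow\CH^*(X\times X)^\times
\]
which agrees with $r$ on an arithmetic subgroup. Suppose, more precisely, that $V$ contains a lattice $U\oplus M$ with $e=\beta$, compatibly with $\beta^\perp/\Q\beta=M_\Q$, and that the group contains the reflection in $e-f$. Then $R=r$ on all of $E(M)$.

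By \emph{weights} we mean eigenvalues of the element of $\so(V)$ which acts by $-1,0,1$ on $\alpha,M,\beta$, or of a complex conjugate of this element under $\Spin(V_\C)$.

\begin{lemma}\label{lem:weights}
The weight spaces of $\CH^*(X)$ of weight greater than $n-1$ have total dimension at most one, and they inject into cohomology.
\end{lemma}

\begin{proof}
Let $z\neq0$ have weight $-j<1-n$, and let $\omega$ be ample. By $\mathfrak{sl}_2$-theory, $\omega^{2j}z\ne0$, where $2j\ge2n-1$. So $z$ has a nonzero component in $\CH^0\oplus\CH^1$, and $z$ is not homologically trivial. On $H^*(X)$, the operator $\omega$ has only one Jordan block of size at least $2n$. The assertion follows by the symmetry of weights.
\end{proof}

\subsection{Existence of equivalences}\label{ss:exist}

Choose $\delta\in H^2(X,\Z)$ corresponding, under parallel transport, to half the exceptional divisor of a Hilbert scheme. Put
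\[
 \Lambda_b=e^{b-\delta/2}\bigl(\Z\alpha\oplus H^2(X,\Z)\oplus\Z\beta\bigr).
\]
For this lattice and for $H^2(X,\Z)$, let $\widehat O^+$ be the group of isometries which preserve the orientation of maximal positive subspaces and act as $\pm1$ on the discriminant group. For $H^2(X,\Z)$ this is the monodromy group \cite[\S9]{Mar11}. We use the following results.

\begin{enumerate}[label=(E\arabic*)]
\item For a K3 surface $S$, the category $D^b(S^{[m]})$ is the equivariant category $\Sym^mD^b(S)=D^b_{\mathfrak S_m}(S^m)$ \cite{BKR,Hai}. There is an identification $\Lambda_0=\widetilde H(S,\Z)\oplus\Z\delta$, where $\delta^2=2-2m$ and $\beta$ is the point class of $S$. An induced autoequivalence $\Phi^{[m]}$ lies over $\Phi^H\oplus1$, and the sign twist $\sgn$ lies over $\id\oplus(-1)$ \cite[\S7]{Bec}. Equivariant duality differs from $\DD$ by $\sgn$ and a twist by $\mathcal O(\pm\delta)$ \cite{Hai}. So for an anti-equivalence, $\Phi^{[m]}$ lies over $\Phi^H\oplus(\pm1)$.
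\item If $U\subset\NS(S)$, every Hodge isometry in $\widehat O^+(\Lambda_0)$ has an autoequivalence of $S^{[m]}$ lying over it \cite[\S9]{Bec}.
\item Birational varieties of $K3^{[n]}$-type are derived equivalent \cite{MSYZ}. The equivalence preserves $\Lambda_0$ \cite[\S9]{Bec}. It fixes $\beta$ and induces the birational identification on $\beta^\perp/\Q\beta$. Indeed, across each wall it is built in \cite[\S1]{MSYZ} from two bundles of the same rank which induce the same Hodge isometry.
\end{enumerate}

Consider a smooth projective family over a smooth connected variety $B$, polarized by a lattice $M$ and everywhere locally complete as an $M$-polarized family. We call a fibre $X$ \emph{generic} if it lies over a generic point relative to a countable algebraically closed field of definition. \emph{We use this word only when $M$ is admissible and has rank at most $12$.} Then $\NS(X)=M$.

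Take an arc $\operatorname{Spec}\C[[t]]\to B$ through any point, with very general tangent vector. Its geometric generic fibre is isomorphic to $X$ via an isomorphism of fields $\overline{\C((t))}\cong\C$. This identifies Chow rings, derived categories and $\ell$-adic cohomology, and we use it without further comment. We freely replace $B$ by an \'etale cover of an open subset.

Call $X_0$ \emph{special} if it is birational to $S_0^{[n]}$ for a K3 surface $S_0$ with $\rho(S_0)=20$. Special fibres are found by choosing a rational positive plane $T_0\subset T_\Q$ as the period. We use the following observation.
\begin{quote}
$(*)$ Let $y_1,\dots,y_k$ be vectors in a rational quadratic space containing $T$, with $k\le\operatorname{rk}T-2$. Then the planes $T_0$ orthogonal to some element of each coset $y_i+T$ are dense.
\end{quote}
This holds because, for each $i$, the hyperplanes $(y_i+t)^\perp\cap T_{\mathbb R}$ with $t\in T$ are dense among all hyperplanes. We shall always have $k\le6$, while $\operatorname{rk}T\ge11$.

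By $(*)$, we can make $b$ algebraic modulo $H^2(X,\Z)$. We can also make a vector $u\perp T$ of divisibility one in a lattice keep divisibility one in $T_0^\perp$. Apply this to the generator $w$ of $H^2(X,\Z)^\perp$ in the Markman--Mukai lattice. Then $T_0^\perp$ contains $U^{\oplus2}$, and Eichler's criterion and \cite[Proposition~5]{Add} show that the fibre is special.

\begin{lemma}\label{lem:cusp}
Let $T\subset\Lambda_b$ have signature $(2,*)$, and let $u\perp T$ be isotropic of divisibility one. Let $X_0$ be special with period $T_0\subset T_\Q$, such that $b$ is algebraic and $u$ has divisibility one in $T_0^\perp$. Assume that $T_0$ avoids a certain locally finite union of hyperplanes, which depends only on the lattice data.

Then there are a special $X_0'$ and an equivalence $D(X_0,b)\to D(X_0',b')$ over an isometry $\Lambda_b\to\Lambda_{b'}$ with the following properties. It takes $u$ to $\beta$ and $T$ into $H^2(X_0',\Q)$, and $T^\perp\cap H^2(X_0',\Z)$ contains an ample class.
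\end{lemma}

\begin{proof}
A twisted line bundle reduces us to $b=0$. By Eichler's criterion, (E2) and (E3), we may assume $u=\beta$. Let $T'\subset H^2(X_0,\Z)$ be the saturation of the image of $T$. Wall divisors have bounded negative square; see \cite[Theorems~1.5 and 1.6]{MSYZ}. We exclude the periods orthogonal to a vector of $T'$ of such a square.

A general positive class in $T'^\perp$ then lies on no wall. A Hodge monodromy operator takes it to an ample class on a birational model $X_0'$, and we apply (E2) and (E3) again. Finally $e^{b'}T_\Q=T'_\Q$ for some $b'\in T'_\Q$. This class is orthogonal to $T_0$, so it is the first Chern class of a twisted line bundle.
\end{proof}

\begin{proposition}\label{prop:exist}
Let $X$ be generic and $b\in H^2(X,\Q)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every $\gamma\in\widehat O^+(\Lambda_b)$ which is trivial on $T$ has an autoequivalence of $D(X,b)$ lying over it. In particular $R$ exists. If $b=\delta/2$, then $R=r$ on $E(M)$.
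\item Let $u\in\Lambda_b\cap V$ be isotropic and of divisibility one in $\Lambda_b$. Then there are a generic $X'$ and an equivalence $D(X,b)\to D(X',b')$ over a Hodge isometry $\Lambda_b\to\Lambda_{b'}$ taking $u$ to $\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a special fibre by $(*)$. On it the equivalences exist by (E2), (E3) and Lemma~\ref{lem:cusp}. Extend them along a very general arc by Lemma~\ref{lem:deform}, and algebraize them by Grothendieck's existence theorem.
\end{proof}

For generic $X$, let $G(X)$ be the group of monodromy operators on $H^2(X,\Z)$ which are trivial on $T$. By Propositions~\ref{prop:exist} and \ref{prop:rigid}, with $b=\delta/2$, it acts on $\CH_0(X)$. Each element acts as some symplectic birational automorphism. By Lemma~\ref{lem:W}, an element induced by $f$ acts as $f_*$.

\section{K3 surfaces}\label{sec:K3}

\subsection{Counting weights}

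\begin{lemma}\label{lem:sym}
Let $X'$ be of $K3^{[m]}$-type, with a representation $R$ as in \S\ref{ss:R}, and write $V=N_\Q\oplus\Q\delta$. Let $\Gamma_1\to\Spin(N)$ be a homomorphism with Zariski dense image, and let $\K$ be a $\Q$-representation of $\Gamma_1$. Suppose given equivariant maps
\[
 v\colon\K\twoheadrightarrow N_\Q,\qquad \mu\colon\Sym^m\K\to\CH^*(X').
\]
Assume that, for all linear forms $l_i$ on $N_\Q$, the iterated derivative $\partial_{l_1v}\cdots\partial_{l_{m-1}v}\colon\Sym^m\K\to\K$ factors through the image of $\mu$.

Then $\Gamma_1$ acts trivially on $K=\ker v$, and there is a unique equivariant splitting $\K=N_\Q\oplus K$. The map $\mu$ is injective on $\Sym^mN_\Q\oplus(\Sym^{m-1}N_\Q\otimes K)$.
\end{lemma}

\begin{proof}
The derivatives exhibit $\K$ as an equivariant quotient of $\operatorname{im}(\mu)\otimes(N_\Q^\vee)^{\otimes(m-1)}$. By Zariski density, $\K$ is a sum of finite-dimensional algebraic representations of $\Spin(N_\Q)$. Hence $v$ splits. The derivatives are jointly injective on the indicated subspace, so $\mu$ is injective there.

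Take the element of $\so(N_\C)$ with eigenvalues $1,0,\dots,0,-1$, and let $x\in N_\C$ have weight $1$. If $K$ were nontrivial, $K_\C$ would contain a vector $z$ of positive weight. Then $\mu(x^m)$ and $\mu(x^{m-1}z)$ would be independent vectors of weight greater than $m-1$. This contradicts Lemma~\ref{lem:weights}.
\end{proof}

We apply this to a Grothendieck group $\K$, with $v$ the Mukai vector and
\begin{equation}\label{eq:mu}
 \mu(E_1\cdots E_m)=\ch\bigl(\operatorname{Ind}_1^{\mathfrak S_m}E_1\boxtimes\dots\boxtimes E_m\bigr)\sqrt{\mathrm{td}}.
\end{equation}
The derivatives factor through $\mu$: forget the equivariant structure, and apply functors $\RHom(F_i,-)$ to $m-1$ of the factors. Note that $\sgn$ acts trivially on the image of $\mu$.

\subsection{Proof of Theorem~\ref{thm:K3}}

Let $N=U\oplus\NS(S)$. Choose an odd prime $\ell\nmid\det N$ and put $m=\ell+1$. The lattice
\[
 M=\NS(S^{[m]})=\NS(S)\oplus\langle-2\ell\rangle
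\]
is admissible, and $c(M)=1$. By (E1), the spherical twist along $\mathcal O_S$ induces an autoequivalence of $S^{[m]}$ over the reflection in $e-f$. By \S\ref{ss:R} and Proposition~\ref{prop:elem}, we have $R=r$ on all of $\Spin(U\oplus M)$, which contains $\Spin(N)$.

Let $\Gamma_1$ be the group of pairs consisting of a symplectic autoequivalence of $S$ and a lift of its action to $\Spin(N)$. It surjects onto $\Spin(N)$ by the derived Torelli theorem. For symplectic $\Phi$, the equivalence $\Phi^{[m]}$ fixes $\sigma^m$ and so is normalized. Lemma~\ref{lem:sym}, with $\K=K_0(S)_\Q$, shows that $\Gamma_1$ acts trivially on $K=\CH_0(S)_{\hom}$.

Every autoequivalence preserves the orientation \cite{HMS}. So every symplectic one of determinant $1$ comes from $\Gamma_1$. The twist along $\mathcal O_S$ has determinant $-1$ and acts trivially on $K$. This proves the symplectic case, and a shift gives the other. \qed

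\subsection{Moduli spaces}\label{ss:moduli}

Let $X=M_\tau(w)$ be a moduli space of stable objects $E_x$ on $S$, and let $f$ be a birational automorphism of $X$. There are an autoequivalence or anti-autoequivalence $\Phi$ of $S$, and an open set $X^\circ$ whose complement has codimension at least two, such that
\begin{equation}\label{eq:BM}
 \Phi(E_x)\cong E_{f(x)}\qquad(x\in X^\circ).
\end{equation}
See \cite[Theorems~1.1, 1.2 and their proofs]{BM} and \cite[\S4]{LYZ}. The isometry $\Phi^H$ fixes $w$. On $w^\perp=H^2(X,\Z)$ it equals $f_*$ for an equivalence, and $-f_*$ for an anti-equivalence.

\begin{corollary}\label{cor:moduli}
Conjecture~\ref{conj} holds if the algebraic part of the Markman--Mukai lattice of $X$ contains $U$.
\end{corollary}

\begin{proof}
Such an $X$ is birational to a moduli space \cite[Proposition~4]{Add}. Theorem~\ref{thm:K3} applies to $\Phi$ or to $\Phi\circ\DD$, and $\DD$ acts trivially on $K$. So $\Phi$ acts trivially on $K$. It also preserves the splitting of Lemma~\ref{lem:sym} and fixes $w$. Hence $[E_{f(x)}]=[E_x]$ in $K_0(S)_\Q$. By \cite{MZ}, the points $f(x)$ and $x$ are rationally equivalent.
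\end{proof}

\section{Noncommutative K3 surfaces}\label{sec:NC}

Let $X$ be generic, and let $f$ be a symplectic birational automorphism of $X$. Write $\widetilde\Lambda$ for the Markman--Mukai lattice, so that $H^2(X,\Z)=w^\perp$ with $q(w)=n-1$. Put $N=T^\perp\subset\widetilde\Lambda$. Thus $N_\Q=M_\Q\oplus\Q w$.

\subsection{Deforming the category}

A \emph{cusp} is a pair $(w',k)$, where $w'\in N$ is primitive and positive, $w'^\perp\cap N$ is admissible, and $k^2\mid q(w')$. To it we attach $m=1+q(w')/k^2$ and the isotropic vector
\[
 u=w'+k\delta\in\widetilde\Lambda\oplus\Z\delta,\qquad\delta^2=2-2m.
\]
This vector has divisibility one. Fix at most five cusps, including $(w,1)$.

Change $B$ so that $f$ is defined on the whole family and is an isomorphism in codimension one on each fibre. By $(*)$, choose a special fibre $X_0$ for which Lemma~\ref{lem:cusp} applies to $S_0^{[m]}$ and $u$, for each chosen cusp. By \cite[Theorem~1.2]{BM}, $X_0$ is a fine moduli space of stable objects of class $w$ on $S_0$, with $\widetilde H(S_0,\Z)=\widetilde\Lambda$. For each cusp we obtain an equivalence
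\[
 \Sym^mD^b(S_0)\cong D(X_0',b')
\]
and a locally complete lattice-polarized family over a base $B'$ through $X_0'$. Its generic transcendental space is $T_\Q$.

Let $\Gamma$ be the group consisting of the autoequivalences of $\A_0=D^b(S_0)$ which act as $1$ on $T$, and the anti-autoequivalences which act as $-1$ on $T$. For $\Phi\in\Gamma$, let $\bar\Phi=\pm\Phi^H$ be the isometry which is trivial on $T$. This gives a surjection $\Gamma\to\widetilde O(N)$. The anti-equivalences map to the isometries which reverse the orientation.

We use the deformation theory of enhanced categories over $\C[t]/t^{k+1}$. For our categories, Hochschild cohomology vanishes in odd and in negative degrees. By \cite[\S5.3]{Lur} and \cite[Theorem~1.1]{BKP}, the lifts of a given deformation to the next order form a torsor under $\HH^2$. An autoequivalence or anti-autoequivalence acts affinely on this torsor. It extends, uniquely, to exactly those lifts which it fixes. All these deformations are smooth and proper over the base.

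Under the isomorphism $\HH^2(S_0)\cong\widetilde H^{1,1}(S_0)$, $\xi\mapsto\xi\cdot\sigma$, the vectors fixed by the equivalences in $\Gamma$ form the subspace $T^{1,1}=T_\C\cap\widetilde H^{1,1}$.

\begin{proposition}\label{prop:NC}
There is a formal deformation $(\A_k)$ of $\A_0$, whose first-order term $\xi\in T^{1,1}$ is very general, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every element of $\Gamma$ extends.
\item For each chosen cusp, $(\Sym^m\A_k)$ is the twisted derived category of the family over $B'$ along a very general arc.
\item Every lift to $\A_k$ of a stable object with class in $N$ lifts further to $\A_{k+1}$.
\item The universal object on $S_0\times X_0$ extends to a twisted family $\mathcal U$ of objects of $(\A_k)$, parametrized by the family over $B$ along a very general arc.
\end{enumerate}
\end{proposition}

\begin{proof}
Taking $\Sym^m$ gives an equivariant affine map between the torsors of lifts. Its linear part $\HH^2(S_0)\to\HH^2(S_0^{[m]})$ is injective, by the K\"unneth formula. The image has dimension $22$, so by (E1) it is the space fixed by $\sgn$. Thus lifts of $\A_k$ correspond bijectively to $\sgn$-fixed lifts of $\Sym^m\A_k$.

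Suppose (a) and (b) hold to order $k$. By Lemma~\ref{lem:deform}, each prolongation of the arc in $B'$ gives a lift of $\Sym^m\A_k$ fixed by $\sgn$ and by $\Gamma$. (For an anti-equivalence, first compose with $\DD$.) Since $\dim B'=\dim T^{1,1}$, these are all the fixed lifts. So the $\Gamma$-fixed lifts of $\A_k$ form a torsor under $T^{1,1}$, and for each cusp they correspond to the prolongations of the arc. This proves (a) and (b) by induction.

(c) Let $E\in\A_k$ be such a lift, with special fibre $E_0$ and obstruction $o\in\Ext^2(E_0,E_0)=\C$. Put $F=\operatorname{Ind}E^{\boxtimes m}$. By the K\"unneth formula, the Hochschild trace of the obstruction of $F$ is $o$ times a nonzero class.

The Mukai vector of $F$ is killed by $T^{1,1}$, that is, by the tangent space of $B'$. Being rational, it is also killed by the complex conjugate operators. Together these operators generate $\so(T_\C)$. So the class remains Hodge along $B'$. By the semiregularity theorem \cite{Pri}, the trace vanishes, and hence $o=0$.

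(d) Suppose $\mathcal U_k$ has been constructed over a deformation $X_k$ of $X_0$ with a gerbe. Lift $X_k$ and the gerbe arbitrarily. The obstruction lies in $\Ext^2(\mathcal U_0,\mathcal U_0)$, whose Leray filtration has graded pieces
\[
 H^0(\mathcal O_{X_0}),\qquad H^1(T_{X_0}),\qquad H^2(\mathcal O_{X_0}).
\]
The first component is the obstruction for the individual objects, and it vanishes by (c). The other two are removed by changing the lift of $X_k$ and the lift of the gerbe.

The classes of stable objects in $N$ span $N_\Q$, and these objects $E$ lift by (c). The determinants of the complexes $\RHom(E,\mathcal U)$ show that the gerbe has finite order and that the line bundles in $M$ extend. So the deformation is algebraic and comes from an arc in $B$. Fourier--Mukai functors are compatible with the action of $\HH^2$ on Hochschild homology. Applying this to $\sigma$ shows that the tangent vector of the arc corresponds to $\pm\xi$ under $w^\perp=H^2(X_0,\Z)$. It is therefore very general.
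\end{proof}

\subsection{The Grothendieck group}

For $j\ge1$, extend scalars to $\C[[t^{1/j}]]$ and take the limit of the categories $\A_k$. Take its rational Grothendieck group modulo the classes of objects killed by a power of $t$. Let $\K$ be the direct limit of these groups over $j$. The group $\Gamma$ acts on $\K$.

The Mukai vector of the special fibre of an object is orthogonal to $\xi$, so it lies in $N$. This gives a surjection $v\colon\K\to N_\Q$. Let $K$ be its kernel.

For each chosen cusp, the arc in Proposition~\ref{prop:NC}(b) gives a generic variety $X'$ of $K3^{[m]}$-type. By Grothendieck's existence theorem, \eqref{eq:mu} defines a map $\mu\colon\Sym^m\K\to\CH^*(X')$. The derivatives factor through $\mu$. Indeed, by the localization sequence, a class which vanishes on the generic fibre comes from objects killed by a power of $t$.

Proposition~\ref{prop:exist}(a) and Lemma~\ref{lem:sym} now give a $\Gamma$-equivariant splitting
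\begin{equation}\label{eq:split}
 \K=N_\Q\oplus K,
\end{equation}
and they show that $\Gamma$ acts on $K$ through a finite quotient of $\widetilde O(N)$.

Let $\Phi_f\in\Gamma$ be given by \eqref{eq:BM} for the restriction of $f$ to $X_0$.

\begin{proposition}\label{prop:MZ}
If $\Phi_f^i$ acts trivially on $K$, then $f_*^i=\id$ on $\CH_0(X)$.
\end{proposition}

\begin{proof}
A point $x$ of $X$ over $\overline{\C((t))}$ gives an object $E_x$ and a class $[E_x]\in\K$. Consider the twisted complex $\mathcal V=\RHom(E_x,\mathcal U)$. Like its special fibre, it has Tor-amplitude $[0,2]$. Along the section $x$, its cohomology is free of ranks $1,2n,1$. On the special fibre, the top cohomology sheaves of $\mathcal V$ and of its dual are skyscrapers of length one. By Nakayama's lemma, these sheaves are therefore line bundles on the section $x$.

Markman's degeneracy formula \cite[Lemma~4]{Mar02} holds in Chow groups \cite{MZ}. Applied on the gerbe, it gives
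\[
 [x]=c_{2n}(-\mathcal V)\in\CH_0(X).
\]
Hence $[x]$ depends only on $[E_x]\in\K$.

Over the formal neighbourhood of $X_0^\circ$, the family $\Phi_f(\mathcal U)$ is classified by a lift of $f|_{X_0^\circ}$. This lift is $f$, because $H^0(X_0^\circ,T_{X_0})=0$. So $E_{f^i(x)}\cong\Phi_f^i(E_x)$ for all $x$ specializing into a dense open subset of $X_0$. By \eqref{eq:split}, $\Phi_f^i$ fixes $[E_x]$. Hence $[f^i(x)]=[x]$. These points lie in no countable union of proper closed subsets, so the equality holds for all points.
\end{proof}

\begin{corollary}\label{cor:virtual}
Let $X$ be generic. For every $b$, the group $R(\Spin(M_\Q))$ acts trivially on $\CH_0(X)$. Every $g\in\Spin(M)$ with $a(g)=1$ satisfies $g_*=\id$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:MZ}, every element of $G(X)$ acts on $\CH_0(X)$ with finite order. A subgroup of finite index in $\Spin(M)$ acts through $R$. It is finitely generated, so by Schur's theorem its image is finite. It is also Zariski dense in the connected group $\Spin(M_\Q)$. This gives the first assertion. The second follows from Propositions~\ref{prop:elem} and \ref{prop:exist}(a), with $b=\delta/2$.
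\end{proof}

\section{The finite quotient}\label{sec:end}

\subsection{From zero-cycles to the category}

For a generic variety $Y$ of $K3^{[m]}$-type with an ample class $\omega$, put
\[
 Z(Y)=\omega^{2m-2}\cdot\CH^*(Y)_{\hom}\subset\CH_0(Y).
\]
By Lemma~\ref{lem:weights}, this is the space of weight $m-1$ in $\CH^*(Y)_{\hom}$, for any twist, and no higher weight occurs there. By Corollary~\ref{cor:virtual}, it generates the subrepresentation $V_{m-1}\otimes Z(Y)$, where $V_j$ is the harmonic part of $\Sym^jV$. Here $Z(Y)$ is identified with $\beta^{m-1}\otimes Z(Y)$. This subrepresentation contains all vectors of weight $m-1$ in $\CH^*(Y)_{\hom}$, for any conjugate grading.

Let $\Theta$ be an autoequivalence or anti-autoequivalence lying over an isometry $\gamma$ which fixes $\beta$ and is $\pm1$ on $T$. Conjugation by $\Theta$ acts on $R$ through $\gamma$, since this holds on an arithmetic subgroup. Therefore
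\begin{equation}\label{eq:top}
 \Theta\ \text{ acts on }\ V_{m-1}\otimes Z(Y)\ \text{ as }\ \Sym^{m-1}\gamma\otimes\Theta|_{Z(Y)}.
\end{equation}

Return to the setting of Section~\ref{sec:NC}. Let $(w',k)$ be a chosen cusp with variety $X'$, and let $\Phi\in\Gamma$ fix $w'$. Then $\bar\Phi$ acts on $w'^\perp_\Q\cong H^2(X',\Q)$ by an element $g'\in G(X')$. If $\Phi$ is an equivalence, then $g'$ is trivial on the discriminant group.

\begin{proposition}\label{prop:transfer}
If $g'$ acts trivially on $Z(X')$, then $\Phi$ acts trivially on $K$.
\end{proposition}

\begin{proof}
Let $\Theta$ be whichever of $\Phi^{[m]}$ and $\Phi^{[m]}\circ\sgn$ lies over $\gamma=\Phi^H\oplus1$. This isometry fixes $u=\beta$. Apply Proposition~\ref{prop:rigid} to $\Theta$ or to $\Theta\circ\DD$. Since $\DD$ acts trivially on zero-cycles, $\Theta$ acts on $\CH_0(X')$ as $\lambda g'_*$ for a sign $\lambda$. So it acts as $\lambda\Sym^m\gamma$ on $V_m\subset H^*(X')$. By \eqref{eq:top}, it acts as $\lambda\Sym^{m-1}\gamma\otimes\id$ on $V_{m-1}\otimes Z(X')$.

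Let $N_j$ be the harmonic part of $\Sym^jN_\Q$. Over $\C$ it is spanned by powers of isotropic vectors, and it occurs exactly once in $V_j$. By Lemmas~\ref{lem:weights} and \ref{lem:sym}, $\mu$ induces on $N_m$ a nonzero multiple of the inclusion $N_m\subset V_m$. Since $\mu$ is equivariant, $\lambda=1$.

In the same way, $\mu$ maps $N_{m-1}\otimes K$ into $V_{m-1}\otimes Z(X')$, by the inclusion tensored with an injection $K\to Z(X')$. Equivariance now shows that $\Phi$ is trivial on $K$.
\end{proof}

Call $g\in G(X)$ \emph{good} if it satisfies one of the conditions (i)--(iii) of Theorem~\ref{thm:main}. By Witt's theorem, conditions (i) and (ii) depend only on the quadratic space $T_\Q$.

\subsection{Maximal transcendental lattices}

\begin{proposition}\label{prop:maxcase}
If $X$ is generic and $T$ is maximal, then every good $g\in G(X)$ acts trivially on $\CH_0(X)$.
\end{proposition}

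\begin{proof}
The lattice $N$ is maximal too, since its discriminant form is opposite to that of $T$. If $N$ is isotropic, it contains $U$ and Corollary~\ref{cor:moduli} applies. So assume that $N$ is anisotropic. Its rank is then $3$ or $4$.

Suppose the rank is $3$. Then every reflection in $G(X)$ is trivial on the discriminant group, and hence is the reflection in a $(-2)$-vector. Otherwise it would extend to an involution of $\widetilde\Lambda$ whose anti-invariant lattice is $2$-elementary of signature $(1,1)$, and every such lattice is isotropic. If $G(X)$ contains a reflection, it is generated by reflections, so all its elements are good. If it contains none, all its elements are birational \cite[Theorem~6.18]{Mar11}.

In both ranks, it therefore suffices to treat a good birational automorphism $f$. By Proposition~\ref{prop:MZ}, we must show that $\Phi_f$ acts trivially on $K$. The cusps used below depend only on the action of $f$ on the lattice, so they can be chosen before $S_0$.

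\emph{$\Spin(N)$ acts trivially.}
In rank $4$, take the cusp $(w',1)$ with $w'$ as in Lemma~\ref{lem:max}(b). Then $N\oplus\Z\delta\cong U\oplus M'$, with $e=u$ and $M'\cong w'^\perp\cap N$. As $c(M')=1$, Propositions~\ref{prop:elem} and \ref{prop:exist}(a) give $R=r$ on all of $\Spin(N\oplus\Z\delta)$. Lemma~\ref{lem:sym} then applies to the whole of $\Spin(N)$.

In rank $3$, write the given element as $g_1g_2$ by Lemma~\ref{lem:max}(c), and take the cusps $(w_i,1)$ with $w_i$ primitive. The associated variety has N\'eron--Severi lattice $w_i^\perp\cap N$. By Corollary~\ref{cor:virtual}, $g_i$ acts trivially on its zero-cycles. Proposition~\ref{prop:transfer} applies.

\emph{Reflections in $(-2)$-vectors act trivially.}
A stable spherical object $E$ with this class lifts, by Proposition~\ref{prop:NC}(c). Its twist acts by $z\mapsto z-\chi(E,z)[E]$, which is the identity on $K$.

\emph{Reflections in $(+2)$-vectors act trivially.}
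Let $\bar\Phi$ be the reflection in $w'$, where $w'^2=2$. Then $\Phi$ is an anti-equivalence, and $\Phi^H=-\bar\Phi$ fixes $w'$. At the cusp $(w',1)$ we have $g'=\id$. Proposition~\ref{prop:transfer} applies.

In rank $4$ these elements generate $\widetilde O(N)$, by Lemma~\ref{lem:max}(a). In rank $3$, the isometry $\bar\Phi_f$ comes from $\Spin(N)$, or is a $(-2)$-reflection, or has determinant $-1$ and reverses the orientation. In the last case $f$ acts as $-1$ on the discriminant group, so either $n=2$ or (iii) fails. Either way (ii) holds. By Lemma~\ref{lem:max}(d), $\bar\Phi_f$ is then the product of a $(+2)$-reflection and an element of $\Spin(N)$.
\end{proof}

\subsection{Isogenies}

\begin{proposition}\label{prop:isog}
Let $Y$ be generic of $K3^{[m]}$-type, with $m-1$ squarefree. Then every good $g\in G(Y)$ acts trivially on $Z(Y)$.
\end{proposition}

\begin{proof}
We use induction on $|\det T|$, where $T=T(Y)$. By Proposition~\ref{prop:maxcase}, we may assume that $T$ is not maximal. Then there are a prime $p$ and a primitive $y\in T$ with $(y,T)\subset p\Z$ and $p^2\mid q(y)$. Take $b=\delta/2+y/p$, so that
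\[
 \Lambda_b=e^{y/p}\bigl(\Z\alpha\oplus H^2(Y,\Z)\oplus\Z\beta\bigr).
\]
Extend $g$ by the identity on $\alpha$ and $\beta$. Since $g$ fixes $y$, it preserves $\Lambda_b$. By Proposition~\ref{prop:exist}(a), there is a normalized autoequivalence $\Theta$ of $D(Y,b)$ over it.

The vector
\[
 u=p\alpha=e^{y/p}\bigl(p\alpha-y+\tfrac{q(y)}p\beta\bigr)
\]
is primitive and isotropic in $\Lambda_b$. It has divisibility one, because the discriminant form of $\Lambda_b$ is anisotropic when $m-1$ is squarefree. Proposition~\ref{prop:exist}(b) gives an equivalence
\[
 \Psi\colon D(Y,b)\to D(Y',b'),\qquad H^2(Y',\Z)=(u^\perp\cap\Lambda_b)/\Z u.
\]
The lattice $u^\perp\cap\Lambda_b$ contains $T$ and $\alpha+y/p$. So $T(Y')$ contains the proper overlattice $T+\Z y/p$ of $T$.

The isometry induced by $g$ on $H^2(Y',\Z)$ is good, since its action on the discriminant group is unchanged. By induction and Proposition~\ref{prop:rigid}, $\Theta$ acts trivially on $\Psi^{-1}Z(Y')$.

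Conjugation by $\Psi$ matches the representations $R$ of $Y$ and $Y'$, since it does so on an arithmetic subgroup. Hence $\Psi^{-1}Z(Y')=\alpha^{m-1}\otimes Z(Y)$. As $g$ fixes $\alpha$, formula \eqref{eq:top} shows that $\Theta$ acts trivially on $Z(Y)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

If $\rho(X)=1$, then $f=\id$. If $\NS(X)$ is isotropic of rank two, then $f^2=\id$ and the coinvariant lattice has rank at most two, so Theorem~\ref{thm:known}(5) applies. If $\rho(X)\ge13$, then $N$ has rank at least $14$ and its discriminant group has at most $10$ generators. So $N$ contains $U$ by Nikulin's theorem, and Corollary~\ref{cor:moduli} applies. We may thus assume that $M=\NS(X)$ is admissible of rank at most $12$.

Suppose first that $X$ is generic. Write $n-1=k^2(m-1)$ with $m-1$ squarefree, and use the cusp $(w,k)$. The element $g'\in G(X')$ attached to $\Phi_f$ is good. Indeed, if (i) and (ii) fail, then $n\ge3$, and (iii) forces $\Phi_f$ to be an equivalence. By Proposition~\ref{prop:isog}, $g'$ acts trivially on $Z(X')$. Propositions~\ref{prop:transfer} and \ref{prop:MZ} give $f_*=\id$.

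In general, place $X$ in a locally complete $M$-polarized family. A generic fibre $X_1$ has the same N\'eron--Severi lattice and the same wall divisors as $X$. By the Torelli theorem \cite{Mar11}, the isometry $f_*$ is induced by a birational automorphism of $X_1$. This automorphism is good, so it acts trivially on $\CH_0(X_1)$.

Specialize its graph to $X$. We obtain an effective cycle $W$, of degree one over the first factor, with $W^*=f^*$ on $H^2$. It acts trivially on $\CH_0(X)$, since points lift and rational equivalence specializes. By Lemma~\ref{lem:W}, we have $f_*=W_*=\id$. \qed

\end{document}
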